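\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\W}{\mathcal W}
\newcommand{\Hn}{\mathcal H^n}
\newcommand{\p}{\partial}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\sd}{\mathbin{\triangle}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Alexandrov's theorem for crystals]{Crystals, Heintze-Karcher's inequality and Alexandrov's theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a sharp Heintze-Karcher inequality and an Alexandrov theorem for the surface energy of an arbitrary convex body, with no assumption of smoothness, strict convexity or symmetry. In every dimension, a bounded connected Lipschitz domain which is critical at fixed volume is a Wulff shape. This proves Maggi's conjecture on critical points of anisotropic energies for Lipschitz domains, including the crystalline case. The results extend to capillary drops in a half-space and in convex polyhedral cones.
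\end{abstract}

\maketitle

\section{Introduction}

By Alexandrov's theorem, round spheres are the only closed connected embedded hypersurfaces of constant mean curvature in $\R^{n+1}$. Ros \cite{Ros87} deduced this from the Heintze-Karcher inequality \cite{HK78}
\[
\int_\Sigma\frac1H\ge\frac{n+1}{n}|E|,
\]
which holds whenever $\Sigma=\p E$ has positive mean curvature.

The inequality can be reached either through Reilly's formula or by sweeping out $E$ with parallel hypersurfaces \cite{HK78,MR91,Br13}. Wang and Xia \cite{WX24} showed that, for capillary problems, the second method belongs to Finsler geometry. Zermelo's navigation turns the capillary condition into a free boundary condition, and the parallel hypersurfaces have to be taken in the navigation metric. Both methods need a metric whose unit ball is smooth and positively curved. This leaves out crystals, whose equilibrium shapes have facets and edges \cite{Ta78}. In this paper we allow the unit ball to be any convex body.

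Let $n\ge1$ and let $W\subset\R^{n+1}$ be a bounded open convex set containing $0$. Put
\[
F(\nu)=\sup_{\xi\in W}\ip{\xi}{\nu},\qquad \p F(\nu)=\{\xi\in\overline W:\ip{\xi}{\nu}=F(\nu)\}.
\]
The sets $c+rW$ are the \emph{Wulff shapes}, and $F$ is \emph{crystalline} if $W$ is a polytope. The container is a nonempty open convex cone $K$ with vertex $0$, and $K=\R^{n+1}$ is allowed. A set $E\subset K$ of finite perimeter, with outer normal $\nu$, has energy
\[
\F(E)=\int_\Sigma F(\nu)\,d\Hn,\qquad \Sigma=K\cap\p^*E .
\]

Suppose that $K$ is polyhedral, and let $\mathfrak X$ be the space of smooth compactly supported vector fields tangent to its faces. The flow $\Phi_t$ of $X\in\mathfrak X$ preserves $K$. In general $\F(\Phi_t(E))$ has only one-sided derivatives. We call $E$ \emph{critical} if
\begin{equation}\label{crit}
\frac{d}{dt}\Big|_{t=0^+}\F(\Phi_t(E))\ge0\quad\text{for all }X\in\mathfrak X\text{ with }\int_\Sigma\ip X\nu=0 .
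\end{equation}
For elliptic integrands, He, Li, Ma and Ge \cite{HLMG09} classified the smooth critical sets. De Rosa, Kolasi\'nski and Santilli then proved the following, after the work of Delgadino and Maggi \cite{DM19} on the area functional.

\medskip
\noindent{\bf Theorem A} (\cite{DKS20}). {\it Let $K=\R^{n+1}$ and let $F$ be a uniformly elliptic norm of class $C^{2,\alpha}$. A critical set $E$ of finite volume with $\Hn(\overline{\p^*E}\setminus\p^*E)=0$ is a finite union of disjoint Wulff shapes of equal radii.}
\medskip

Maggi \cite{Ma18} conjectured that Wulff shapes account for all critical sets of finite perimeter, for \emph{every} convex $W$; see also \cite{DMMN18}. Morgan \cite{Mo05} treated curves in the plane. In higher dimensions the closest result known to us is due to Delgadino, Maggi, Mihaila and Neumayer \cite{DMMN18}. They classify limits of smooth sets whose mean curvatures, for elliptic integrands converging to $F$, become constant at a rate which compensates the loss of ellipticity. The existence of such an approximation is a hypothesis of their theorem. The capillary results of Jia, Wang, Xia and Zhang \cite{JWXZ22,JWXZ23,JWXZ24} and the recent stability estimates of \cite{SP26} concern smooth elliptic integrands.

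To state our results we need two definitions. A bounded nonempty open set $E\subset K$ is a \emph{Lipschitz drop} if, near each $x\in\overline{K\cap\p E}$,
\[
E=K\cap\{x_{n+1}<u(x')\},
\]
where $u$ is Lipschitz and the last axis of the orthonormal coordinates $(x',x_{n+1})$ is parallel to the faces of $K$ containing $x$. For $K=\R^{n+1}$ this just means that $E$ is a bounded open set with Lipschitz boundary. For $c\in\overline K$ write
\[
\W_r(c)=(c+rW)\cap K,\qquad T_cK=\bigcup_{s>0}s(K-c).
\]
We call $\W_r(c)$ a \emph{Wulff cap} of radius $r$ if it equals $c+(rW\cap T_cK)$. For $K=\R^{n+1}$ the Wulff caps are the Wulff shapes. Our main result is the following.

\begin{theorem}\label{thm1}
Let $W$ be any bounded open convex set containing $0$, and let $K$ be $\R^{n+1}$ or a convex polyhedral cone. A Lipschitz drop is critical if and only if it is a finite union of disjoint Wulff caps of equal radii. In particular, a bounded connected Lipschitz domain in $\R^{n+1}$ is critical if and only if it is a Wulff shape.
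\end{theorem}

We say that $H\in L^\infty(\Sigma)$ is a \emph{mean curvature} of a Lipschitz drop if there is a measurable field $\xi$ on $\Sigma$, called a Cahn-Hoffman field (cf. \cite{BNP01}), with $\xi\in\p F(\nu)$ a.e. and
\begin{equation}\label{weak}
L_\xi(X):=\int_\Sigma\big(F(\nu)\dv X-\ip{\nu}{DX\,\xi}\big)=\int_\Sigma H\ip X\nu\qquad\text{for all }X\in\mathfrak X .
\end{equation}
If $F$ and $\Sigma$ are smooth, this says that $H$ is the anisotropic mean curvature and that the free boundary condition holds. On a facet, $\xi$ and $H$ need not be unique. The next inequality holds for every choice.

\begin{theorem}\label{thm2}
Let $W$ and $K$ be as in Theorem \ref{thm1}, and let $E$ be a Lipschitz drop with a mean curvature $H>0$. Then
\begin{equation}\label{HK}
\int_\Sigma\frac{F(\nu)}{H}\ge\frac{n+1}{n}|E| .
\end{equation}
If $E$ is connected, equality holds if and only if $E$ is a Wulff cap of some radius $R$ and $H=n/R$ a.e.
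\end{theorem}

The proof also applies to local minimizers. For these we need no regularity assumption, and the cone is arbitrary.

\begin{theorem}\label{thm3}
Let $W$ be as above, let $K$ be any open convex cone, and let $E\subset K$ have finite perimeter and $0<|E|<\infty$. Suppose that, for some $\varepsilon>0$, we have $\F(E)\le\F(G)$ for all $G\subset K$ with $|G|=|E|$ and $|G\sd E|<\varepsilon$. Then $E$ is a single Wulff cap, up to a null set.
\end{theorem}

Capillary energies are included by navigation in a constant wind, as in \cite[Section 4.3]{WX24}. Let $\F_0$ be the energy of a convex body $W_0$, and let $P_j$ be the faces of $K$, with outer normals $\bar N_j$.

\begin{corollary}\label{cor}
Suppose that $\omega_j=\ip{v_0}{\bar N_j}$ for some $v_0$ in the interior of $W_0$. Then Theorems \ref{thm1}--\ref{thm3} hold for the capillary energy
\[
\F_0(E)+\sum_j\omega_j\Hn(P_j\cap\p^*E),
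\]
with $W$ the interior of $W_0-v_0$. In particular, in a half-space in the partial wetting regime, a connected critical Lipschitz drop is a Winterbottom shape \cite{Wi67} or a Wulff shape which does not meet the wall.
\end{corollary}

The classical argument breaks down because the normal map $x-t\xi(x)$ is only measurable and has no Jacobian. Smoothing $W$ alone does not help: the resulting mean curvature of a polyhedron vanishes on its faces and concentrates on its edges. So we move $E$ together with $W$. We first extend $\xi$ to a calibration. We then perform one step of the scheme of \cite{ATW93,LS95}, with time step $h$ and a smooth body within distance $O(h^2)$ of $W$. The calibration shows that the curvature of the new set is close to $H$ outside a set of small area, with constants independent of ellipticity. We pass to the limit in a tube inequality which records the size of the inscribed Wulff shapes. This gives the equality case without a strong maximum principle.

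We do not settle Maggi's conjecture for all sets of finite perimeter. The Lipschitz hypothesis is used only to build the calibration in Proposition \ref{lip}. Everything else holds for sets of finite perimeter which have a variational mean curvature in the sense of Definition \ref{var}.

The paper is organized as follows. Section 2 proves the tube inequality for smooth $W$. Section 3 introduces variational mean curvatures and constructs them. In Section 4 we treat general $W$ and prove the results above. The appendix contains the density estimates.

\section{Smooth Wulff shapes}

From now on $K$ is an arbitrary open convex cone unless stated otherwise, and all sets $E,G,G'$ are subsets of $K$ of finite volume. We put $\F(G)=\infty$ if $G$ has infinite perimeter in $K$. Otherwise we write
\[
\Sigma_G=K\cap\p^*G,\qquad\Gamma_G=\overline{\Sigma_G},\qquad d\mu_G=F(\nu_G)\,d\Hn|_{\Sigma_G}.
\]
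We call $G$ \emph{$\Lambda$-minimal} if $|G|>0$ and $\F(G)\le\F(G')+\Lambda|G\sd G'|$ for all $G'$. By Lemma \ref{dens}, such a set can be taken to be a bounded union of components of $K\setminus\Gamma_G$. We always use this open representative.

Let $\rho(v)=\inf\{r>0:v\in rW\}$ be the gauge of $W$. For $y\in G$ and $x\in\Gamma_G$ define
\begin{align*}
\varrho_G(y)&=\min_{x'\in\Gamma_G}\rho(x'-y),\\
\tau_G(x)&=\max\{r\ge0:\ \W_r(c)\subset G\text{ and }x\in c+r\overline W\text{ for some }c\in\overline K\}.
\end{align*}
Since $\W_r(y)$ is connected, it lies in $G$ for $r\le\varrho_G(y)$. By compactness, the maximum is attained and $\tau_G$ is bounded and upper semicontinuous. For $s\ge0$ put
\[
\Theta_s(\tau,H)=\int_s^{\max(s,\tau)}\Big(1-\frac{tH}{n}\Big)_+^n\,dt .
\]

\begin{proposition}\label{smooth}
Assume that $\p W$ is smooth and positively curved. Let $f$ be bounded and continuous on $\overline K$, and let $G$ with $|G|>0$ minimize $\F(G)-\int_Gf$. Then
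\[
|\{y\in G:\varrho_G(y)>s\}|\le\int\Theta_s(\tau_G,f)\,d\mu_G\qquad\text{for all }s\ge0 .
\]
\end{proposition}

The argument is that of \cite{HK78,MR91}, adapted to nonsmooth sets in the spirit of \cite{DM19,DKS20,HS22}. It uses no regularity theory beyond the density estimates. In the rest of this section we assume the hypotheses of Proposition \ref{smooth} and write $\varrho=\varrho_G$. Recall that $D^2F(p)$ annihilates $p$ and is positive definite on $p^\perp$, and that
\begin{equation}\label{dual}
F(\nabla\rho(v))=1,\qquad DF(\nabla\rho(v))=\frac{v}{\rho(v)} .
\end{equation}

\begin{lemma}\label{barrier}
Let $x\in\Gamma_G$. Let $\psi$ be smooth near $x$, with $\psi(x)=0$, $\nabla\psi(x)\ne0$ and $K\cap\{\psi<0\}\subset G$ near $x$. Put $Z=DF(\nabla\psi)$. If $x\in\p K$, assume that $\ip{Z(x)}{\bar N}>0$ for every outer unit normal $\bar N$ of $K$ at $x$. Then $\dv Z(x)\ge f(x)$.
\end{lemma}

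\begin{proof}
Adding $|\cdot-x|^4$ to $\psi$ changes neither $Z(x)$ nor $\dv Z(x)$. After doing so, the sets $A_\epsilon=(K\setminus G)\cap\{\psi<\epsilon\}$, taken in a fixed small ball about $x$, shrink to $x$ as $\epsilon\downarrow0$. They have positive volume by Lemma \ref{dens}. We have $Z\in\overline W$, and $\ip Z\nu=F(\nu)$ on the level sets of $\psi$. Also $\ip Z{\bar N}\ge0$ on $\p K$ near $x$. For almost every small $\epsilon$, the divergence theorem and minimality give
\[
\int_{A_\epsilon}\dv Z\ge\F(G\cup A_\epsilon)-\F(G)\ge\int_{A_\epsilon}f .
\]
Divide by $|A_\epsilon|$ and let $\epsilon\to0$.
\end{proof}

The next lemma plays the role of the surjectivity lemmas in \cite{WX24,JWXZ24}.

\begin{lemma}\label{wall}
If $y\in G$, $x\in\Gamma_G$ and $\rho(x-y)=\varrho(y)$, then $x\in K$.
\end{lemma}

\begin{proof}
Suppose that $x\in\p K$, and put $t=\varrho(y)$. Every outer unit normal $\bar N$ of $K$ at $x$ satisfies $\ip{x-y}{\bar N}\ge\dist(y,\p K)>0$. Fix one such normal.

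If $\bar N$ is parallel to $\nabla\rho(x-y)$, the two vectors point in the same direction. Then $K\setminus\W_t(y)$, and hence $K\setminus G$, has density zero at $x$. This contradicts Lemma \ref{dens}.

Otherwise let $\ell(p)=\ip{x-p}{\bar N}$, which is positive on $K$, and consider
\[
\psi=\rho(\cdot-y)-t+\sigma\ell-M\ell^2 .
\]
For any $\sigma,M>0$ we have $K\cap\{\psi<0\}\subset\W_t(y)\subset G$ near $x$. By \eqref{dual}, $Z(x)\to(x-y)/t$ as $\sigma\to0$. Fix $\sigma$ so small that Lemma \ref{barrier} applies and $\nabla\psi(x)$ is not parallel to $\bar N$. Then $\dv Z(x)$ equals a quantity independent of $M$ minus $2M\,D^2F(\nabla\psi(x))[\bar N,\bar N]$. It tends to $-\infty$ as $M\to\infty$, which contradicts Lemma \ref{barrier}.
\end{proof}

The function $\varrho$ is locally semiconcave in $G$. By Alexandrov's differentiability theorem, at almost every $y\in G$ it has a second order expansion, and $\nabla\varrho$ is differentiable relative to its domain. Call such points \emph{regular}. Wherever $\varrho$ is differentiable, a minimizing point $x$ satisfies $\nabla\varrho(y)=-\nabla\rho(x-y)$. So this point is unique, and by \eqref{dual} it equals
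\[
\pi(y)=y+\varrho(y)\,DF(-\nabla\varrho(y)).
\]

\begin{lemma}\label{jac}
Let $y$ be regular, $t=\varrho(y)$, $x=\pi(y)$ and $T=\nabla\varrho(y)^\perp$. Then $D\pi(y)$ maps $T$ to itself, $tf(x)<n$, and
\[
\det\big(D\pi(y)|_T\big)\ge\Big(1-\frac{tf(x)}{n}\Big)^{-n}.
\]
\end{lemma}

\begin{proof}
Let $A=D^2F(-\nabla\varrho(y))$, a positive definite operator on $T$. Regard the Hessians of $\varrho$ at $y$ and of $\rho$ at $x-y$ as symmetric operators on $T$. Then $D\pi|_T=I-tA\,D^2\varrho$. Differentiating \eqref{dual} gives $tA\,D^2\rho=I$. Since $\varrho\le\rho(x-\cdot)$ with equality at $y$, we also have $D^2\varrho\le D^2\rho$. Hence, for $\sigma>0$, the operator
\[
I-tA(D^2\varrho-\sigma I)=tA(D^2\rho-D^2\varrho+\sigma I)
\]
has positive eigenvalues $a_i^\sigma$. As $\sigma\to0$ they converge to the eigenvalues $a_i\ge0$ of $D\pi|_T$.

Let $\phi$ be the second order Taylor polynomial of $\varrho$ at $y$, minus $\frac\sigma2|\cdot-y|^2$. Then $\phi\le\varrho$ near $y$. On the hypersurface $S=\{\phi=t\}$ put $\zeta=DF(-\nabla\phi)$. The map $(y',t')\mapsto y'+t'\zeta(y')$ is a diffeomorphism from a neighborhood of $(y,t)$ in $S\times\R$ onto a neighborhood of $x$. Define $\psi=t'-t$ there. Points of $K$ with $\psi<0$ lie in some $\W_t(y')$, and hence in $G$.

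Since $D\zeta$ preserves the tangent spaces of $S$, the level sets of $\psi$ have the same normals as $S$ at corresponding points. So $Z=DF(\nabla\psi)$ equals $\zeta(y')$ at $y'+t'\zeta(y')$. By Lemmas \ref{wall} and \ref{barrier},
\[
f(x)\le\dv Z(x)=\frac1t\sum_{i=1}^n\Big(1-\frac1{a_i^\sigma}\Big).
\]
Letting $\sigma\to0$, we get $a_i>0$ and $\sum1/a_i\le n-tf(x)$. The arithmetic-geometric mean inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{smooth}]
Consider $\Psi=(\pi,\varrho)$, which maps the regular points into $\Gamma_G\times\R$. It is Lipschitz on each of countably many measurable pieces of its domain \cite[3.1.8]{Fe69}, so the area formula applies. Put $\nu=-\nabla\varrho/|\nabla\varrho|$, so that $|\nabla\varrho|=1/F(\nu)$. The Jacobian $J$ of $\Psi$ is at least $|\nabla\varrho|\det(D\pi|_T)$. By Lemma \ref{jac},
\begin{equation}\label{J}
1\le F(\nu)\Big(1-\frac{\varrho\, f(\pi)}{n}\Big)_+^n J .
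\end{equation}
Since $J>0$ and $\Hn(\Gamma_G\setminus\Sigma_G)=0$, almost every $y$ has $x=\pi(y)\in\Sigma_G$. For such $y$ the set $\W_{\varrho(y)}(y)$ touches $G$ from inside at $x$. Therefore $\nu=\nu_G(x)$, $\varrho(y)\le\tau_G(x)$, and $y=x-\varrho(y)DF(\nu_G(x))$. In particular $\Psi$ is injective on these points. Integrate \eqref{J} over $\{\varrho>s\}$ and apply the area formula.
\end{proof}

\section{Variational mean curvature}

From now on $W$ is arbitrary. For a $\Lambda$-minimal set $E$, let $d$ be the Euclidean distance to $\Gamma_E$ on $\overline K$, taken negative in $E$. Since $K$ is convex, $d$ is continuous. The following notion refines that of \cite{BGT87} by prescribing a trace on $\Sigma=\Sigma_E$.

\begin{definition}\label{var}
Let $0<|E|<\infty$ and $\F(E)<\infty$. A function $H\in L^\infty(\Sigma)$ is a \emph{variational mean curvature} of $E$ if there are $\kappa\in L^\infty(K)$ and $C>0$ such that
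\begin{equation}\label{V1}
\F(G)-\F(E)\ge\int_K(\chi_G-\chi_E)\kappa\qquad\text{for all }G,
\end{equation}
and, for every continuous function $\varphi$ on $\R^{n+1}$,
\begin{equation}\label{V2}
\limsup_{h\downarrow0}\frac1h\int_{K\cap\{|d|<h\}}|\kappa-\varphi|\le C\int_\Sigma|H-\varphi| .
\end{equation}
\end{definition}

Note that \eqref{V1} makes $E$ $\Lambda$-minimal, so $d$ is defined.

\begin{lemma}\label{HB}
Let $K$ be polyhedral. A Lipschitz drop is critical if and only if it has a constant mean curvature in the sense of \eqref{weak}.
\end{lemma}

\begin{proof}
The measurable selections $\xi\in\p F(\nu)$ form a nonempty, convex, weakly compact subset $\mathcal C$ of $L^2(\Sigma;\R^{n+1})$. We have $\F(\Phi_t(E))=\int_\Sigma F(\operatorname{cof}(D\Phi_t)\nu)$ and
\[
\operatorname{cof}(D\Phi_t)\nu=\nu+t\big((\dv X)\nu-(DX)^T\nu\big)+O(t^2).
\]
So the derivative in \eqref{crit} is $\max_{\xi\in\mathcal C}L_\xi(X)$. In particular, \eqref{weak} with constant $H$ implies \eqref{crit}.

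Conversely, assume \eqref{crit} and let $\mathfrak X_0=\{X\in\mathfrak X:\int_\Sigma\ip X\nu=0\}$. For $X_1,\dots,X_k\in\mathfrak X_0$, the compact convex set $\{(L_\xi(X_1),\dots,L_\xi(X_k)):\xi\in\mathcal C\}$ contains $0$. Otherwise a separating functional would give a linear combination $X$ with $\max_\xi L_\xi(X)<0$. By weak compactness, some $L_\xi$ vanishes on all of $\mathfrak X_0$. It is then a multiple of $X\mapsto\int_\Sigma\ip X\nu$.
\end{proof}

\begin{proposition}\label{lip}
Let $K$ be polyhedral. Every mean curvature $H$ of a Lipschitz drop $E$ is a variational mean curvature.
\end{proposition}

\begin{proof}
Cover $\Gamma_E$ by finitely many cylinders $U_i=B'\times I$ in which $K=K'\times\R$ and $E=K\cap\{x_{n+1}<u(x')\}$, with the graph staying away from the top and bottom of $U_i$. In $K\cap U_i$ extend $\xi=(\xi',\xi_{n+1})$ and $H$ vertically:
\[
z_i(x)=\xi(x',u(x')),\qquad H_i(x)=H(x',u(x')).
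\]
Use \eqref{weak} with a field equal to $\phi(x')e_{n+1}$ near the graph. This gives
\begin{equation}\label{graph}
\int_{K'}\big(\ip{\xi'}{\nabla\phi}+H\phi\big)\,dx'=0
\end{equation}
for $\phi\in C_c^\infty(B')$, and then for all Lipschitz $\phi$ with compact support in $B'$. Let $\psi\in C_c^\infty(U_i)$. Apply \eqref{graph} to $\phi=\int_I\psi\,dx_{n+1}$ and to $\phi=\int_{-\infty}^{u}\psi\,dx_{n+1}$. We obtain, respectively,
\begin{equation}\label{green}
\int_K\big(\ip{z_i}{\nabla\psi}+H_i\psi\big)=0,\qquad
\int_E\big(\ip{z_i}{\nabla\psi}+H_i\psi\big)=\int_\Sigma\psi\ip\xi\nu .
\end{equation}

Choose $0\le\psi_i\in C_c^\infty(U_i)$ with $\sum\psi_i\le1$ everywhere and $\sum\psi_i=1$ near $\Gamma_E$. Define
\[
z=\sum_i\psi_iz_i,\qquad\kappa=\sum_i\big(\psi_iH_i+\ip{\nabla\psi_i}{z_i}\big).
\]
Then $z\in\overline W$, and $\kappa$ is bounded with bounded support. By \eqref{green} we have $\int_E\kappa=\F(E)$, and for every smooth function $g$
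\[
\int_Kg\kappa=-\int_K\ip z{\nabla g}\le\int_KF(-\nabla g).
\]
Take $g(x)=\int_G\eta_\epsilon(y-x)\,dy$, where $\eta_\epsilon$ is a mollifier supported in $K$. Since $K+K\subset K$ and $F$ is sublinear, $\int_KF(-\nabla g)\le\F(G)$. Letting $\epsilon\to0$ gives $\int_G\kappa\le\F(G)$, and \eqref{V1} follows.

Near $\Gamma_E$ we have $\sum\nabla\psi_i=0$. So for any continuous function $\varphi$ and any continuous vector field $Y$,
\[
|\kappa-\varphi|\le\sum_i\big(\psi_i|H_i-\varphi|+|\nabla\psi_i|\,|z_i-Y|\big)
\]
there. On the support of $\psi_i$, the layer $\{|d|<h\}$ lies in $\{|x_{n+1}-u(x')|<Ch\}$. Hence the left side of \eqref{V2} is at most
\[
C\int_\Sigma|H-\varphi|+C\int_\Sigma|\xi-Y|,
\]
with $C$ independent of $\varphi$ and $Y$. The last integral can be made arbitrarily small.
\end{proof}

\begin{proposition}\label{loc}
Let $E$ be as in Theorem \ref{thm3}. There is $m_0>0$ such that
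\begin{equation}\label{scale}
\F(G)\ge\F(E)\big(|G|/|E|\big)^{\frac n{n+1}}\qquad\text{whenever }|G\sd E|\le m_0 .
\end{equation}
Moreover the constant $\lambda=\frac{n}{n+1}\F(E)/|E|$ is a variational mean curvature of $E$.
\end{proposition}

\begin{proof}
Put $m=|G\sd E|$ and choose $s$ with $|sG|=|E|$. Then
\[
|sG\sd E|\le s^{n+1}m+|sE\sd E|,
\]
which tends to $0$ with $m$. So for small $m$ we have $\F(E)\le s^n\F(G)$, which is \eqref{scale}. Use Taylor's formula for small $m$, and $\F(G)\ge0$ otherwise. It follows that for all $G$
\[
\F(G)-\F(E)\ge\lambda(|G|-|E|)-C\min(m^2,m).
\]
In particular $E$ is $\Lambda$-minimal. By Lemma \ref{dens}, $|K\cap\{|d|<h\}|\le C_0h$ for $h\le1$. So at least half of $G\sd E$ lies where $|d|\ge\min(1,m/2C_0)$, and
\[
\min(m^2,m)\le C\int_{G\sd E}\min(|d|,1).
\]
Thus \eqref{V1} holds with $\kappa=\lambda-C_1\max(-1,\min(1,d))$ for large $C_1$. Finally \eqref{V2} follows from \eqref{layer}.
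\end{proof}

\section{Crystals and Heintze-Karcher-type inequality}

\subsection{A tube inequality}

\begin{theorem}\label{tube}
Let $H$ be a variational mean curvature of $E$. Then
\begin{equation}\label{tubeineq}
|\{y\in E:\varrho_E(y)>s\}|\le\int\Theta_s(\tau_E,H)\,d\mu_E\qquad\text{for all }s\ge0 .
\end{equation}
\end{theorem}

\begin{proof}
Choose a continuous $\varphi$ with $|\varphi|\le\|H\|_\infty$, and put $\eta=\int_\Sigma|H-\varphi|$. We can make $\eta$ as small as we wish. The constants $c,C$ below do not depend on $\varphi$, nor on the parameters $h$ and $\sigma$.

\smallskip
\emph{Step 1. The approximating sets.} Let $L=\|\kappa\|_\infty+\|H\|_\infty+1$ and $T(a)=\max(-L,\min(L,a))$. For small $h>0$ choose a convex $W_h$ with smooth, positively curved boundary and
\[
W\subset W_h\subset(1+h^2)W .
\]
Let $\F_h$ be its energy, and set $f_h=\varphi-T(d/h)$. Then $|f_h|\le2L$, and $f_h\le-1$ outside a bounded set. By the direct method, $\F_h(G)-\int_Gf_h$ has a minimizer $G_h$.

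We have $\F\le\F_h\le(1+h^2)\F$. Comparing $G_h$ with $E$ and using \eqref{V1}, we get
\begin{equation}\label{comp}
\int_K(\chi_{G_h}-\chi_E)\kappa\le\F_h(G_h)-\F(E)\le\int_K(\chi_{G_h}-\chi_E)f_h+h^2\F(E).
\end{equation}
On $G_h\sd E$ the functions $\chi_{G_h}-\chi_E$ and $d$ have the same sign. Therefore
\[
\int_{G_h\sd E}\big(|T(d/h)|-|\kappa-\varphi|\big)\le h^2\F(E).
\]
Where $|d|\ge Lh$ the integrand is at least $1$. By \eqref{V2}, as $h\to0$,
\begin{equation}\label{diss}
\int_{G_h\sd E}\min\Big(\frac{|d|}h,1\Big)\le\int_{K\cap\{|d|<Lh\}}|\kappa-\varphi|+h^2\F(E)\le h\,\big(C\eta+o(1)\big).
\end{equation}

\smallskip
\emph{Step 2. Convergence.} By \eqref{diss} and Lemma \ref{dens}, $|G_h\sd E|\to0$. In particular $|G_h|>0$ for small $h$, and $G_h$ is $2L$-minimal for $\F_h$. Write $\Gamma_h,\mu_h,\varrho_h,\tau_h$ for the objects of Section 2 attached to $G_h$ and $W_h$. The density estimates \eqref{d1} and \eqref{d2} hold for $G_h$ uniformly in $h$.

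If $x\in\Gamma_h$ and $|d(x)|\ge r$, then $K\cap B_r(x)$ lies in $E$ or is disjoint from it. So for $r<r_0$,
\begin{equation}\label{mass}
|(G_h\sd E)\cap B_r(x)|\ge cr^{n+1}.
\end{equation}
Hence $\sup_{\Gamma_h}|d|\to0$, and all the $G_h$ lie in a fixed ball. It follows that
\begin{equation}\label{lhs}
|\{y\in E:\varrho_E>s\}|\le\liminf_{h\to0}|\{y\in G_h:\varrho_h>s\}| .
\end{equation}
By \eqref{comp}, $\F_h(G_h)\to\F(E)$. By lower semicontinuity, $\mu_E(U)\le\liminf\mu_h(U)$ for every open $U\subset\R^{n+1}$. Together these give $\mu_h\to\mu_E$ weakly.

Suppose that $x_h\in\Gamma_h$ and $x_h\to x$. Along a subsequence, the Wulff shapes realizing $\tau_h(x_h)$ converge. The limit $c+rW$ has $c\in\overline K$, $x\in c+r\overline W$ and $\W_r(c)\subset E$. Thus $\limsup\tau_h(x_h)\le\tau_E(x)$. The function $\Theta_s$ is continuous, and nondecreasing in $\tau$. Approximating the upper semicontinuous function $\Theta_s(\tau_E,\varphi)$ from above by continuous functions, we conclude that
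\begin{equation}\label{rhs}
\limsup_{h\to0}\int\Theta_s(\tau_h,\varphi)\,d\mu_h\le\int\Theta_s(\tau_E,\varphi)\,d\mu_E .
\end{equation}

\smallskip
\emph{Step 3. The curvature of $G_h$.} We turn \eqref{diss} into an area bound by a covering argument, as in \cite{LS95}. Fix $\sigma\in(0,1)$ and let $A_h=\{x\in\Gamma_h:|d(x)|\ge\sigma h\}$. Take a maximal $\sigma h$-separated subset of $A_h$, consisting of $N$ points. The balls of radius $\sigma h/2$ about these points are disjoint, and $|d|/h\ge\sigma/2$ on them. By \eqref{mass} and \eqref{diss},
\[
cN\sigma(\sigma h)^{n+1}\le h\,(C\eta+o(1)).
\]
The balls of radius $\sigma h$ cover $A_h$, so \eqref{d2} gives
\begin{equation}\label{bad}
\mu_h(A_h)\le CN(\sigma h)^n\le\frac{C\eta+o(1)}{\sigma^2}.
\end{equation}
On $\Gamma_h\setminus A_h$ we have $|f_h-\varphi|\le\sigma$.

\smallskip
\emph{Step 4. Passage to the limit.} The functions $\tau_h$ and $f_h$ are uniformly bounded, and $\Theta_s$ is Lipschitz on bounded sets. By Proposition \ref{smooth},
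\[
|\{y\in G_h:\varrho_h>s\}|\le\int\Theta_s(\tau_h,\varphi)\,d\mu_h+C\sigma+C\mu_h(A_h).
\]
Let $h\to0$ and use \eqref{lhs}, \eqref{rhs} and \eqref{bad}. Replacing $\varphi$ by $H$ costs at most $C\eta$, so
\[
|\{y\in E:\varrho_E>s\}|\le\int\Theta_s(\tau_E,H)\,d\mu_E+C\sigma+\frac{C\eta}{\sigma^2}.
\]
Finally let $\eta\to0$ and then $\sigma\to0$.
\end{proof}

\subsection{Heintze-Karcher-type inequality}

For $c\in\overline K$ put $v_c=|W\cap T_cK|$. Since $K\subset T_cK$, we have $v_c\ge|W\cap K|>0$. Also $r^{-n-1}|\W_r(c)|\to v_c$ as $r\to0$. Applying the divergence theorem to $x-c$ on $c+(RW\cap T_cK)$, we find
\begin{equation}\label{cap}
\F(\W_R(c))\le\int_{c+(R\p W\cap T_cK)}F(\nu)=(n+1)R^nv_c .
\end{equation}
Equality holds if and only if $c+(R\p W\cap T_cK)\subset\overline K$. By convexity this means that $\W_R(c)$ is a Wulff cap. In that case $|\W_R(c)|=R^{n+1}v_c$.

\begin{theorem}\label{HKvar}
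Let $H>0$ be a variational mean curvature of $E$. Then \eqref{HK} holds. Suppose that equality holds, and let $R$ be the largest radius of a set $\W_r(c)\subset E$. Then there are $c_1,\dots,c_k\in\overline K$, with $k\ge1$, such that the sets $\W_R(c_i)$ are Wulff caps and distinct components of $E$. Up to $\Hn$-null sets, their boundaries in $K$ form a partition of $\{H=n/R\}$.
\end{theorem}

\begin{proof}
We have $\Theta_0(\tau,H)\le\frac{n}{(n+1)H}$, with equality only if $\tau\ge n/H$. So \eqref{tubeineq} with $s=0$ gives \eqref{HK}. In the case of equality,
\begin{equation}\label{tau}
\frac nH\le\tau_E\le R\qquad\text{a.e. on }\Sigma .
\end{equation}
Let $\Sigma_R=\{H=n/R\}$, and let $Q$ be the nonempty set of all $c\in\overline K$ with $\W_R(c)\subset E$.

Take distinct points $c_1,\dots,c_k\in Q$. For small $r$ the sets $\W_r(c_i)$ are disjoint. If $y\in\W_r(c_i)$, then $y+(R-r)\overline W\subset c_i+RW$, and the open set $c_i+RW$ does not meet $\Gamma_E$. Hence $\varrho_E(y)>R-r$. By \eqref{tubeineq} with $s=R-r$, and by \eqref{tau},
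\[
\sum_i|\W_r(c_i)|\le\frac{r^{n+1}}{(n+1)R^n}\,\mu_E\Big(\Big\{\frac nR\le H<\frac n{R-r}\Big\}\Big).
\]
Divide by $r^{n+1}$ and let $r\to0$. This gives
\begin{equation}\label{count}
(n+1)R^n\sum_iv_{c_i}\le\mu_E(\Sigma_R).
\end{equation}
So $Q$ is finite, and we may assume that $Q=\{c_1,\dots,c_k\}$.

By \eqref{tau}, $\tau_E=R$ a.e. on $\Sigma_R$. So almost every point of $\Sigma_R$ lies on one of the sets $S_i=K\cap(c_i+R\p W)$. Since $\W_R(c_i)\subset E$, the two outer normals agree a.e. on $\Sigma\cap S_i$. By \eqref{cap},
\[
\mu_E(\Sigma_R)\le\sum_i\mu_E(\Sigma_R\cap S_i)\le\sum_i\F(\W_R(c_i))\le(n+1)R^n\sum_iv_{c_i}.
\]
By \eqref{count} all three inequalities are equalities. The first says that the $S_i$ overlap in null sets, and the second that almost all of $S_i$ lies in $\Sigma_R$. The third says that each $\W_R(c_i)$ is a Wulff cap. Since $\Gamma_E$ is closed, $S_i\subset\Gamma_E$. Thus $\W_R(c_i)$ is open and closed in $E$, so it is a component. These components are distinct because their boundaries are.
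\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
The inequality, and the necessity of the condition for equality, follow from Proposition \ref{lip} and Theorem \ref{HKvar}. Conversely, a Wulff cap of radius $R$ has $R\,\F(E)=(n+1)|E|$ by \eqref{cap}. This is equality in \eqref{HK} for $H=n/R$.
\end{proof}

\subsection{Alexandrov-type theorem}

\begin{theorem}\label{Alex}
Suppose that a constant $\lambda$ is a variational mean curvature of $E$. Then $\lambda>0$, and $E$ is a finite union of disjoint Wulff caps of radius $n/\lambda$. The energy of $E$ is the sum of the energies of these caps.
\end{theorem}

\begin{proof}
Since $E$ is bounded, $sE\sd E\subset\{|d|\le C|s-1|\}$ for $s$ near $1$. Apply \eqref{V1} with $G=sE$ and \eqref{V2} with $\varphi=\lambda$. We get
\[
(s^n-1)\F(E)\ge\lambda(s^{n+1}-1)|E|-o(|s-1|).
\]
Letting $s\to1$ from both sides gives the Minkowski formula $n\F(E)=(n+1)\lambda|E|$. So $\lambda>0$ and equality holds in \eqref{HK}.

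Theorem \ref{HKvar} now shows that $R=n/\lambda$ and $\F(E)=\sum_i\F(\W_R(c_i))$. The total volume of the caps is $\frac R{n+1}\F(E)=|E|$. Hence the open set $E$ has no other component.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
A critical Lipschitz drop has a constant variational mean curvature, by Lemma \ref{HB} and Proposition \ref{lip}. So Theorem \ref{Alex} applies.

Conversely, let $\W_R(c)$ be a Wulff cap and $X\in\mathfrak X$. The field
\[
Y=(\dv X)(x-c)-DX\,(x-c)-nX
\]
is divergence free. The faces of $K$ wetted by the cap contain $c$, so $Y$ is tangent to them. Hence $Y$ has zero flux through $K\cap\p\W_R(c)$. This is \eqref{weak} with $\xi=(x-c)/R$ and $H=n/R$. Sum over the caps and use Lemma \ref{HB}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
By Proposition \ref{loc} and Theorem \ref{Alex}, $E$ is a union of $k$ Wulff caps of the same radius $R$. Suppose that $k\ge2$. The first cap carries the same fraction $\alpha\in(0,1)$ of the volume and of the energy. Shrink it about its center by a factor $s<1$ close to $1$, and leave the others unchanged. Then \eqref{scale} gives
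\[
1-\alpha+\alpha s^n\ge(1-\alpha+\alpha s^{n+1})^{\frac n{n+1}} .
\]
This contradicts the strict concavity of $t\mapsto t^{n/(n+1)}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $F_0$ be the support function of $W_0$. That of $W_0-v_0$ is $F_0(\nu)-\ip{v_0}\nu$. The divergence theorem gives
\[
-\int_\Sigma\ip{v_0}\nu=\sum_j\ip{v_0}{\bar N_j}\,\Hn(P_j\cap\p^*E).
\]
So the capillary energy is exactly $\F$. In a half-space, $v_0$ exists if and only if $-F_0(-\bar N)<\omega<F_0(\bar N)$, which is the partial wetting regime. A Wulff cap then either has its center on the wall, in which case it is a Winterbottom shape, or is a Wulff shape contained in $K$.
\end{proof}

\appendix
\section{Density estimates}

The following estimates are standard; compare \cite[Chapter 21]{Ma12}. We include the proof because it is essential here that the constants do not depend on the ellipticity of $F$.

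\begin{lemma}\label{dens}
Let $G$ be $\Lambda$-minimal. There are $c,r_0>0$, depending only on $n$, $K$, $\Lambda$ and the extreme values of $F$ on the unit sphere, such that for $x\in\Gamma_G$ and $r<r_0$
\begin{gather}
\min\big(|G\cap B_r(x)|,\,|(K\setminus G)\cap B_r(x)|\big)\ge cr^{n+1},\label{d1}\\
cr^n\le\mu_G(B_r(x))\le r^n/c .\label{d2}
\end{gather}
Moreover $\Gamma_G$ is compact and $\Hn(\Gamma_G\setminus\Sigma_G)=0$. Up to a null set, $G$ is a bounded union of components of $K\setminus\Gamma_G$. For $h\le1$, the $h$-neighborhood $\Gamma_G^h$ of $\Gamma_G$ has volume at most $Ch$, with $C$ depending on $G$. For continuous $\varphi\ge0$,
\begin{equation}\label{layer}
\limsup_{h\downarrow0}\frac1h\int_{\Gamma_G^h}\varphi\le C\int\varphi\,d\mu_G .
\end{equation}
\end{lemma}

\begin{proof}
Since $x+K\subset K$, the convex set $K\cap B_r(x)$ contains a ball of radius comparable to $r$. So the relative isoperimetric inequality holds in these sets with a uniform constant. Applying it in large balls gives $|A|^{n/(n+1)}\le CP(A;K)$ for bounded $A\subset K$.

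Let $m(r)=|G\cap B_r(x)|$, which is positive for $r>0$. Comparison with $G\setminus B_r(x)$ gives, for a.e. $r$,
\[
\mu_G(B_r(x))\le Cm'(r)+\Lambda m(r).
\]
This proves the upper bound in \eqref{d2}. It also gives $m^{n/(n+1)}\le C(m'+m)$. For $r<r_0$ the last term can be absorbed, and integration yields $m(r)\ge cr^{n+1}$. Comparison with $G\cup(K\cap B_r(x))$ gives the other half of \eqref{d1}. The relative isoperimetric inequality then gives the lower bound in \eqref{d2}.

The measure $\mu_G$ is finite and concentrated on $\Sigma_G$. So the lower bound in \eqref{d2} implies that $\Gamma_G$ is bounded and that $\Hn(\Gamma_G\setminus\Sigma_G)=0$. The function $\chi_G$ is a.e. constant on each component of $K\setminus\Gamma_G$. Outside a ball containing $\Gamma_G$, every component of $K$ has infinite volume, so $G$ is bounded.

Finally take a maximal $h$-separated set $\{x_j\}\subset\Gamma_G$. The balls $B_{2h}(x_j)$ cover $\Gamma_G^h$. The balls $B_{h/2}(x_j)$ are disjoint, and each has $\mu_G$-measure at least $ch^n$ for small $h$. This gives the volume bound and \eqref{layer}.
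\end{proof}

\end{document}
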